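\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\qq}{\mathbf{q}}
\newcommand{\hq}{\hat{\mathbf{q}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gs}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
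\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\diam}{diam}

\title{The rigid $O(n)$ loop model on random planar maps\\
for arbitrary loop weight: phase diagram and scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every loop weight $n>0$ and arbitrary face weights we determine when the rigid $O(n)$ loop model on bipartite planar maps is well defined, and which solution of its fixed-point equation describes it. This extends results of Budd and Chen beyond $n=2$, where uniqueness of the solution breaks down. The correct solution is singled out by a sharp bound involving an elliptic nome.

For $n>2$ and bounded face degrees we show that there are exactly three critical phases and identify the Gromov--Hausdorff--Prokhorov limit in each. Maps with $N$ vertices converge to the Brownian sphere, the Brownian tree or the $3/2$-stable tree, at scales $N^{1/4}$, $N^{1/2}$ and $N^{1/3}$. The convergence to the Brownian sphere also holds in the generic critical phase for $n\le 2$. It rests on a first passage percolation argument for Boltzmann maps with unbounded face degrees.
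\end{abstract}

\section{Introduction}

\subsection{Motivation}
The rigid $O(n)$ loop model of Borot, Bouttier and Guitter \cite{BBG} is tractable because the part of a map outside all loops is an ordinary Boltzmann map, whose face weights solve a fixed-point equation. Budd \cite[Theorem 1]{Budd} proved that for $n\le2$ every solution of this equation describes the model. In an appendix to the same paper Chen established the phase diagram for $0<n<2$ and bounded face degrees. The value $n=2$ was later analysed by Kammerer \cite{Kam} and by A\"id\'ekon, Da Silva and Hu \cite{ADH}. To our knowledge the range $n>2$ has not been treated rigorously, and the scaling limit of the graph distance has not been found in any critical phase with $n>0$. Brownian geometry is expected in the generic critical phase, see \cite[Section 1.1]{ADH}.

For $n>2$ there are predictions from the matrix model of loops on triangulations. Eynard and Kristjansen \cite{EK} found critical points with string susceptibility exponent $1/2$, and Durhuus and Kristjansen \cite{DK} found further points with exponents $1/3,1/4,\ldots$. The closest rigorous results concern other models. Critical Fortuin--Kasteleyn maps with $q>4$, which carry fully packed loops of weight $\sqrt q>2$, converge to Brownian trees by Feng \cite{Feng} in infinite volume and by the preprint \cite{OAI1} in finite volume. The preprints \cite{OAI2} treat $q\le4$. Maps weighted by their number of blocks undergo a transition between the Brownian sphere, the $3/2$-stable tree and the Brownian tree \cite{Stu20,FS,Stu26}.

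We show that the same transition occurs in the rigid model for each $n>2$, and we locate it exactly. One difference from block-weighted maps is that the inside of a loop can serve as a shortcut, so the largest loop-free part of the map is not isometrically embedded. Local changes of distances of this kind were studied by Curien and Le Gall \cite{CLG} on triangulations and by Leh\'ericy \cite{Leh} on quadrangulations and uniform maps. Their proofs use skeleton decompositions, which are not available for the face degrees that occur here.

\subsection{Main results}

\subsubsection{Admissibility for every loop weight}
All maps are planar, bipartite and rooted at an oriented edge. The \emph{perimeter} is the degree of the root face, and the other faces are \emph{internal}. A \emph{loop-decorated map} $\mm$ is a map with a set of disjoint simple cycles of its dual, the \emph{loops}. These avoid the root face, visit only quadrangles, and cross each of them between opposite sides. Given $g,n>0$ and a non-negative sequence $\qq=(q_k)_{k\ge1}$, set
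\[
\wt(\mm)=\prod_{\text{loops }\mathcal L}n\,g^{|\mathcal L|}\ \prod_f q_{\deg(f)/2},
\]
where $f$ runs over the internal faces not visited by a loop. Let $F^{(p)}$ be the total weight in perimeter $2p$, and $W^{(p)}(\qq)$ the total weight of the maps without loops. The triple $(\qq,g,n)$, respectively the sequence $\qq$, is \emph{admissible} if these are finite for all $p\ge1$.

Deleting the edges crossed by loops breaks $\mm$ into \emph{components}. The one containing the root is the \emph{gasket} $\gs$. An internal face of $\gs$ of degree $2k$ is either a face of $\mm$, or contains a ring of $2k$ quadrangles around a loop-decorated map of perimeter $2k$, its \emph{filling}. So if the triple is admissible, the \emph{gasket weights} $\hat q_k=q_k+ng^{2k}F^{(k)}$ satisfy $W^{(p)}(\hq)=F^{(p)}$, and hence \cite{BBG}
\begin{equation}\label{eq:fp}
\hat q_k=q_k+n\,g^{2k}\,W^{(k)}(\hq),\qquad k\ge1.
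\end{equation}
By a \emph{solution} we mean an admissible sequence $\hq$ satisfying \eqref{eq:fp}. Its \emph{modulus} is
$\tau=g\lim_{p}W^{(p+1)}(\hq)/W^{(p)}(\hq)$.

For $\tau\in(0,1)$ let $\rK=\rK(\tau)$ and $\rK'=\rK(\sqrt{1-\tau^2})$ be the complete elliptic integrals of the first kind. The nome $\varrho=e^{-\pi\rK'/\rK}$ increases from $0$ to $1$ with $\tau$. Set $\tau_n=1$ for $n\le2$, and for $n>2$ define $\tau_n\in(0,1)$ by
\[
\varrho(\tau_n)+\varrho(\tau_n)^{-1}=n .
\]
Write $\lambda=n/2$ and, for $p,k\ge1$,
\begin{equation}\label{eq:defs}
h_p=4^{-p}\binom{2p}{p},\qquad a_p=h_p\tau^p,\qquad A_{pk}=\frac{p}{p+k}\,a_pa_k,\qquad b_k=g^{-k}(\one_{\{k=1\}}-q_k).
\end{equation}
We will see that $I+\lambda A$ is invertible for $\tau<1$. Let
\[
\psi(\tau)=(I+\lambda A)^{-1}a,\qquad \cU(\tau)=\frac12\sum_{k\ge1}b_k\,\psi_k(\tau).
\]
The functions $\psi_k$ depend on $n$ only. The function $\cU$ is analytic on $[0,\tau_\qq)$, where $\tau_\qq$ is the minimum of $1$ and the radius of convergence of $\sum_k b_kx^k$. Let $\tau_*\le\tau_\qq$ be maximal such that $\cU'>0$ on $[0,\tau_*)$. Let $u_*$ be the left limit of $\cU$ at $\tau_*$, with $u_*=0$ if $\tau_*=0$.

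\begin{theorem}[Admissibility]\label{thm:adm}
For all $g,n>0$ and all $\qq$ the following are equivalent:
\[
\text{\textup{(a)} $(\qq,g,n)$ is admissible;}\qquad
\text{\textup{(b)} \eqref{eq:fp} has a solution;}\qquad
\text{\textup{(c)} $u_*\ge1$.}
\]
In that case exactly one solution has modulus $\tau\le\tau_n$. It is the sequence of gasket weights, and $\tau$ is the root of $\cU(\tau)=1$ in $(0,\tau_*]$. The expected number of vertices of the Boltzmann loop-decorated map is finite if and only if $n\le2$ or $\tau<\tau_n$. For every $n>2$ there are triples for which \eqref{eq:fp} has a second solution.
\end{theorem}

Every solution has modulus at most $1$, so Theorem~\ref{thm:adm} contains \cite[Theorem 1]{Budd}. It also shows that both conclusions drawn there, namely $F^{(p)}=W^{(p)}(\hq)$ for any solution and finiteness of the expected volume, can fail for every $n>2$.

\subsubsection{The phase diagram}
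In the next two theorems we assume that
\begin{equation}\label{eq:hyp}
\qq\text{ is finitely supported},\qquad q_1<1,\qquad \tau_*<1 .
\end{equation}
One always has $\tau_*\le\tau_n$, so the last condition is automatic for $n>2$. Exactly one of the following holds:
\begin{itemize}
\item[(G)] the \emph{generic} phase: $\tau_*<\tau_n$;
\item[(B)] the \emph{branched} phase: $\tau_*=\tau_n$ and $\cU''(\tau_*)\ne0$;
\item[(D)] the \emph{dual} phase: $\tau_*=\tau_n$ and $\cU''(\tau_*)=0$.
\end{itemize}
For $n\le2$ only (G) occurs, and for $u_*=1$ it is the generic critical phase of \cite{BBG,Budd}. Let $F^{(p)}_N$ be the total weight of the loop-decorated maps of perimeter $2p$ with $N$ vertices. Set $\varpi=1$ if $q_k>0$ for some even $k$, and $\varpi=2$ otherwise. By Euler's formula $F_N^{(p)}=0$ unless $N\equiv p+1\pmod\varpi$, and limits in $N$ are taken along these values.

\begin{theorem}[Phase diagram]\label{thm:phase}
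Assume \eqref{eq:hyp}. For each $p$ there is a $C_p>0$ such that
\[
F^{(p)}_N\sim C_p\,u_*^{-N}N^{\gamma-2},\qquad
\gamma=-\tfrac12\text{ in (G)},\quad \gamma=\tfrac12\text{ in (B)},\quad\gamma=\tfrac13\text{ in (D)}.
\]
For $n>2$ all three phases occur for quadrangulations, $q_k=q\one_{\{k=2\}}$. With $\omega=\pi/\rK(\tau_n)$ put
\[
\rho_n=\frac{3\tau_n}{4(1+\tau_n^2)-\omega^2},\qquad g_n=\frac{\omega^2}{2(n-2)\tau_n}.
\]
Then (G), (B) and (D) correspond to $q/g>\rho_n$, $q/g<\rho_n$ and $q/g=\rho_n$. In the last two cases the triple is admissible if and only if $q\le4\rho_n\,g\,(1-g/g_n)$.
\end{theorem}

\subsubsection{The geometry of large loop-decorated maps}
Fix $p\ge1$ and sample a loop-decorated map $\mm_N$ of perimeter $2p$ with $N$ vertices proportionally to its weight. Equip its vertex set with the graph distance $d_\mm$, which uses all edges, and the uniform probability measure.

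\begin{theorem}[Scaling limits]\label{thm:limit}
Assume \eqref{eq:hyp}. There is a constant $c>0$ such that, in distribution for the Gromov--Hausdorff--Prokhorov topology,
\begin{itemize}
\item in phase (G), $(\mm_N,cN^{-1/4}d_\mm)$ converges to the Brownian sphere;
\item in phase (B), $(\mm_N,cN^{-1/2}d_\mm)$ converges to the Brownian continuum random tree;
\item in phase (D), $(\mm_N,cN^{-1/3}d_\mm)$ converges to the $3/2$-stable tree.
\end{itemize}
In phase (G) the fraction of vertices in the largest component converges in probability to $D(\tau_*)$, where
\begin{equation}\label{eq:D}
D(\tau)=\prod_{j\ge1}\frac{1-n\varrho^j+\varrho^{2j}}{1+n\varrho^j+\varrho^{2j}} .
\end{equation}
\end{theorem}

For $n>2$ this settles all finitely supported weights. For $n\le2$ it leaves out the non-generic case $\tau_*=1$, where the conjectured limits are other Liouville quantum gravity metrics. We prove nothing about distances in that case.

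\subsection{Outline}
Section~\ref{sec:fp} reduces \eqref{eq:fp} to the scalar equation $\cU(\tau)=1$ and proves Theorem~\ref{thm:adm}. Section~\ref{sec:phase} proves Theorem~\ref{thm:phase}. Section~\ref{sec:trees} collects estimates on random trees, and Section~\ref{sec:branched} applies them to phases (B) and (D). Section~\ref{sec:fpp} shows that in phase (G) the shortcuts through the loops multiply large distances by a constant. Section~\ref{sec:end} completes the proof of Theorem~\ref{thm:limit}. The letters $c,C$ denote positive constants that may change from line to line.

\section{The fixed-point equation}\label{sec:fp}

\subsection{Undecorated maps}
We give each vertex an additional weight $u>0$. For a sequence $\hq$ put $\hat c_k=g^{-k}\hat q_k$ and $w_p=g^pW^{(p)}(\hq)$. We use the following classical facts \cite{BDG,MM,Cur}. The sequence $\hq$ is admissible if and only if the concave function
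\[
U(x)=\frac{x}{4g}-\frac12\sum_{k\ge1}\hat c_kh_kx^k
\]
takes the value $u$. If $\tau=4gR$ is the first point where it does, then the maps of perimeter $2p$ with a marked unweighted vertex have total weight $\binom{2p}{p}R^p$. Integrating in $u$ gives
\begin{equation}\label{eq:disk}
w_p=h_p\int_0^\tau x^pU'(x)\,\rmd x\le ua_p,\qquad
\frac{\partial w_p}{\partial u}=a_p,\qquad
\frac{\partial w_p}{\partial\hat c_k}=\frac12A_{pk}.
\end{equation}
The last identity uses $\partial\tau/\partial\hat c_k=\frac12a_k\,\partial\tau/\partial u$. Derivatives are understood as weights of maps with a marked vertex or face, so by monotone convergence \eqref{eq:disk} also holds at critical points. The first identity shows that $\tau$ is the modulus defined above.

Now let $\hq$ be the gasket weights of an admissible triple. Marking a face and inserting a ring in it produces the matrix $\lambda A$. Therefore the loop-decorated maps of perimeter $2p$ with a marked vertex surrounded by exactly $j$ loops have total weight $g^{-p}((\lambda A)^ja)_p$, and
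\begin{equation}\label{eq:Phi}
g^p\,\partial_uF^{(p)}=\Phi_p(\tau),\qquad\Phi\coloneqq\sum_{j\ge0}(\lambda A)^ja .
\end{equation}

\subsection{The spectrum of $A$}
Let $B$ be the transpose of $A$ and $P=\mathrm{diag}(1,2,\ldots)$. With primes for derivatives in $\tau$,
\begin{equation}\label{eq:alg}
A+B=aa^{\top},\qquad AP=PB,\qquad \tau a'=Pa,\qquad \tau A'=(Pa)a^\top .
\end{equation}
For $\tau<1$ the entries decay exponentially, so $A$ and $B$ are trace class on $\ell^2$. Both are conjugate by $P^{\pm1/2}$ to the symmetric matrix with entries $\sqrt{pk}\,a_pa_k/(p+k)$. It is positive semidefinite because $1/(p+k)=\int_0^1s^{p+k-1}\rmd s$. In particular $I+\lambda A$ and $I+\lambda B$ are invertible. The next lemma is close to the elliptic diagonalisation of operators counting lattice walks in \cite{Winding}.

\begin{lemma}\label{lem:spec}
For $\tau\in(0,1)$ the non-zero eigenvalues of $A$ and of $B$ are simple and equal to $2/(\varrho^j+\varrho^{-j})$, $j\ge1$.
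\end{lemma}
\begin{proof}
For a bounded function $f$ on $[0,1]$ and $y<1$ let
\[
\mathcal Hf(y)=\frac{\sqrt{1-y}}{\pi}\int_0^1\frac{f(s)}{1-ys}\,\frac{\rmd s}{\sqrt{s(1-s)}} .
\]
The map $y\mapsto\sqrt{1-y}$ sends $\Omega=\mathbb C\setminus[1,\infty)$ to a half-plane. It shows that $\mathcal Hf$ is the Poisson integral in $\Omega$ of the boundary values $f(1/y)$. We have $\mathcal H1=1$. For $k\ge1$ the function $\mathcal H[s^k]=\sqrt{1-y}\sum_ih_{i+k}y^i$ is sent to $kh_k/\sqrt{1-y}$ by $y\partial_y+k$. Hence
\begin{equation}\label{eq:poisson}
\mathcal H[s^k](y)=\sum_{p\ge0}\frac{k}{p+k}h_ph_k\,y^p,\qquad |y|<1,\quad h_0=1.
\end{equation}

Let $\sn$ be the Jacobi function of modulus $\tau$. The map $v\mapsto y=\tau^2\sn^2v$ sends the strip $|\mathrm{Im}\,v|<\rK'$ onto $\Omega$, with fibres $\pm v+2\rK\mathbb Z$. So $f(y)=\cos(\pi jv/\rK)$ is a bounded holomorphic function on $\Omega$, real for $y<1$. The shift $v\to v\pm i\rK'$ replaces $y$ by $\tau^2/y$. Thus on the slit $\mathrm{Re}f(y)=\sigma f(\tau^2/y)$, with $\sigma=\cosh(\pi j\rK'/\rK)=(\varrho^j+\varrho^{-j})/2$. It follows that
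\begin{equation}\label{eq:eigen}
f=\sigma\,\mathcal H[f(\tau^2\,\cdot)].
\end{equation}
If $f=\sum_pf_py^p$, then by \eqref{eq:poisson} the vector $(\tau^pf_p)_{p\ge1}$ is an eigenvector of $B$ with eigenvalue $1/\sigma$. Finally Jacobi's formula for $2\rK/\pi$ gives
\[
\operatorname{tr}B=\frac12\sum_{k\ge1}h_k^2\tau^{2k}=\frac12\Big(\frac{2\rK}{\pi}-1\Big)=\sum_{j\ge1}\frac{2}{\varrho^j+\varrho^{-j}} .
\]
All eigenvalues are non-negative, so there are no others.
\end{proof}

Thus $\lambda A$ has spectral radius less than $1$ for $\tau<\tau_n$, and equal to $1$ at $\tau_n$ if $n>2$. Its entries are positive, so the top eigenvector is positive. Removing the first row and column therefore strictly lowers the spectral radius.

Let $\phi=(I+\lambda B)^{-1}a$, so that $a\cdot\phi=a\cdot\psi$. Since $I-\lambda A=I+\lambda B-\lambda aa^\top$, the formula for the determinant of a rank-one perturbation and Lemma~\ref{lem:spec} give
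\[
1-\lambda\,a\cdot\phi=\frac{\det(I-\lambda A)}{\det(I+\lambda B)}=D,
\]
with $D$ as in \eqref{eq:D}. So $D>0$ for $\tau<\tau_n$, and $D$ has a simple zero at $\tau_n$ if $n>2$. Moreover
\begin{equation}\label{eq:dual}
(I-\lambda A)\phi=Da,\qquad(I-\lambda B)\psi=Da .
\end{equation}
For $\tau<\tau_n$ it follows from \eqref{eq:alg} and \eqref{eq:dual} that
\begin{equation}\label{eq:Phiid}
\Phi=\frac{\phi}{D},\qquad1+\lambda\,a\cdot\Phi=\frac1D,\qquad
\tau\Phi'=\frac1D(I-\lambda A)^{-1}Pa=\frac{P\psi}{D^2}.
\end{equation}
In particular $\phi>0$ there. For $n>2$ the vector $\phi(\tau_n)$ is a non-negative eigenvector of $A$, so it is positive too.

\subsection{Reduction to one variable}
Equation \eqref{eq:fp} reads $\hat c_k=g^{-k}q_k+nw_k$, that is,
\begin{equation}\label{eq:U}
U(x)=\frac12\sum_{k\ge1}(b_k-nw_k)h_kx^k .
\end{equation}
Inserting this in \eqref{eq:disk} gives $w=\frac12B(b-nw)$, which is linear once $\tau$ is fixed. For $\tau<\tau_\qq$ let $w(\tau)=\frac12(I+\lambda B)^{-1}Bb$ be its solution. Let $U_\tau$ be the corresponding function \eqref{eq:U}, and set $\ff(\tau)=U_\tau'(\tau)$.

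\begin{lemma}\label{lem:ode}
For $\tau<\tau_\qq$ we have
\[
U_\tau(\tau)=\cU(\tau),\qquad2\tau\ff=\sum_kkb_k\phi_k,\qquad\cU'=D\,\ff,\qquad w'=\ff\,\phi .
\]
\end{lemma}
\begin{proof}
The vector $v=b-nw$ satisfies $(I+\lambda B)v=b$. Hence $a\cdot v=\psi\cdot b$. Since $(I+\lambda A)P\phi=Pa$, also $Pa\cdot v=P\phi\cdot b$. These are the first two identities. Differentiating $(I+\lambda A)\psi=a$ gives $(I+\lambda A)\tau\psi'=D\,Pa$, so $\tau\psi'=D\,P\phi$, which proves the third. Differentiating $w=\frac12Bv$ gives $(I+\lambda B)\tau w'=\frac12(Pa\cdot v)\,a=\tau\ff\,a$, which proves the fourth.
\end{proof}

Consequently $\tau_*\le\tau_n$, and $\ff>0$ on $[0,\tau_*)$.

\subsection{Proof of Theorem \ref{thm:adm}}
The gasket decomposition shows that (a) implies (b). Conversely let $\hq$ be a solution. By induction on $j$, the maps of perimeter $2p$ in which loops are nested at most $j$ deep have total weight at most $W^{(p)}(\hq)$. Hence $F^{(p)}\le W^{(p)}(\hq)$, and (b) implies (a). This holds for any vertex weight $u$.

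A solution of modulus $\tau$ satisfies $\sum_k\hat c_ka_k<\infty$. By \eqref{eq:disk} we have $w_k\ge c_x h_kx^k$ for every $x<\tau$, with $c_x>0$. These two facts force $\tau\le\tau_\qq$. If $\tau<\tau_\qq$, then $w=w(\tau)$ and $u=\cU(\tau)$.

Assume (a), and let $\tau(u)$ be the modulus of the gasket weights at vertex weight $u\le1$. Up to the factor $2g$ it counts loop-decorated maps of perimeter $2$ with a marked gasket vertex. It is therefore a power series in $u$ with non-negative coefficients and $\tau(0)=0$. For $u<1$ we get $\cU(\tau(u))=u$, so $\cU'>0$ on $[0,\tau(1))$. Hence $\tau(1)\le\tau_*\le\tau_n$ and $\cU(\tau(1)-)=1$, which gives (c).

Assume (c) and take $0<\tau<\tau_*$. By Lemma~\ref{lem:ode}, $w(\tau)=\int_0^\tau\ff\phi$ is positive, so $\hat c_k=g^{-k}q_k+nw_k(\tau)$ defines non-negative weights. The concave function $U_\tau$ has positive derivative at $\tau$, so $\tau$ is the first point where it equals $\cU(\tau)$. By \eqref{eq:disk} these weights are a solution for the vertex weight $u=\cU(\tau)$. At that vertex weight $g^pF^{(p)}\le w_p(\tau)\le u$. Letting $u\uparrow1$ proves (a).

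For uniqueness, take $u=1$ and a solution $\tilde w$ of modulus $\tau\le\tau_n$. Let $w\le\tilde w$ correspond to the gasket weights, and suppose $\Delta=\tilde w-w\ne0$. Both are fixed points of a map given by power series with non-negative coefficients, whose Jacobian at $\tilde w$ is $\lambda A(\tau)$. Each series is convex along the segment from $w$ to $\tilde w$. The convexity is strict, because each variable appears squared in some monomial. Therefore $\Delta<\lambda A\Delta$ in every coordinate. If $\tau<1$, pairing with the positive left eigenvector of $\lambda A$, whose eigenvalue is at most $1$, gives a contradiction. If $\tau=1$, then $\lambda\le1$, and we use
\begin{equation}\label{eq:stoch}
h_p+\sum_{k\ge1}\frac{p}{p+k}h_ph_k=h_p\int_0^1\frac{ps^{p-1}}{\sqrt{1-s}}\,\rmd s=1 .
\end{equation}
Since $\Delta_p\le h_p\to0$, the sequence $\Delta$ has a maximum, at which $\Delta_p<(1-h_p)\Delta_p$. This is again a contradiction.

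By \eqref{eq:Phi} the expected number of vertices is $\Phi_p(\tau)/w_p$. For $n\le2$, \eqref{eq:stoch} gives $\Phi_p\le1$. For $n>2$, \eqref{eq:Phiid} and monotone convergence show that $\Phi_p(\tau)$ is finite for $\tau<\tau_n$ and infinite at $\tau_n$.

Finally let $n>2$ and $\qq=0$, so that $\ff=\phi_1/(2g\tau)$. By \eqref{eq:dual}, $\phi_p/a_p=D+\lambda\sum_k\frac{p}{p+k}a_k\phi_k$. This is continuous in $\tau$ uniformly in $p$, and at least $\lambda a_1\phi_1/2>0$ at $\tau_n$. So $\phi$ and $\ff$ remain positive up to some $\tau>\tau_n$, which we take close enough to $\tau_n$ that $\psi_1(\tau)>0$. Choose $g=\psi_1(\tau)/2$, so that $\cU(\tau)=1$. As above, $w(\tau)$ yields a solution. Its modulus exceeds $\tau_n$, so it differs from the gasket weights.\qed

\section{Proof of Theorem \ref{thm:phase}}\label{sec:phase}
A map of perimeter $2p$ has $p+1+\sum_f(\deg(f)/2-1)$ vertices, the sum being over internal faces. A vertex weight $u$ is thus equivalent to replacing $(q_k,g)$ by $(u^{k-1}q_k,ug)$, which divides $\cU$ by $u$. This changes neither the phase nor the law of $\mm_N$. So we may assume $u_*=1$, and we do so from now on except in Section~\ref{sec:quad}.

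\subsection{Singularity analysis}
If $\ff(\tau_*)=0$, then $w'(\tau_*)=0$ by Lemma~\ref{lem:ode}. Since all $w_k(\tau_*)$ are positive,
\begin{equation}\label{eq:simple}
\ff'(\tau_*)=U_{\tau_*}''(\tau_*)<0 .
\end{equation}
Hence $\cU'=D\ff$ has a simple zero at $\tau_*$ in (G) and (B), and a double zero in (D). Also $\ff(\tau_*)>0$ in (B), while $\ff(\tau_*)=0$ in (G) and (D). Near $u=1$ the function $\tau(u)$ is therefore a convergent series in $(1-u)^{1/e}$, with $e=2,2,3$ in (G), (B), (D), and with non-zero linear term.

We check that there are no other dominant singularities than those due to the period. The series $\tau(u)/u$ is a series in $u^\varpi$. It contains the terms $1$ and $u^2$, and $u^{k-1}$ whenever $q_k>0$. So if $|u|\le1$ and $u^\varpi\ne1$, then $|\tau(u)|<\tau_*$. For complex $|\tau|<\tau_n$ the entries of $A(\tau)$ are dominated by those of $A(|\tau|)$. Thus $I\pm\lambda A$ are invertible, $\cU$ and $\Phi$ are analytic, and $D\ne0$. Moreover
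\[
4g\,\ff(\tau(u))=1-2g\sum_kk\,\hat c_k(u)\,h_k\,\tau(u)^{k-1},
\]
where the $\hat c_k(u)$ have non-negative coefficients. The subtracted term is at most $1$ at $u=1$, and strictly smaller in modulus at the points considered. So $\cU'(\tau(u))\ne0$ there, and $\tau(u)$ extends analytically.

The transfer theorem \cite[Chapter VI]{FlS} now applies to $g^pNF^{(p)}_N=[u^{N-1}]\Phi_p(\tau(u))$. In (B) and (D) the function $\Phi_p=\phi_p/D$ has a simple pole at $\tau_*$. The singularity is $(1-u)^{-1/e}$, so $F_N^{(p)}\sim C_pN^{1/e-2}$. In (G) the function $\Phi_p$ is analytic at $\tau_*$ with $\Phi_p'>0$, so $F_N^{(p)}\sim C_pN^{-5/2}$. In that case we also record that, for $N\equiv0\pmod\varpi$,
\begin{equation}\label{eq:ratio}
[u^{N-1}]\tau(u)\sim CN^{-3/2},\qquad gNF_N^{(1)}\sim\Phi_1'(\tau_*)\,[u^{N-1}]\tau(u).
\end{equation}

\subsection{Quadrangulations}\label{sec:quad}
By Lemma~\ref{lem:ode}, $\ff$ has the sign of $\rho(\tau)-q/g$, where $\rho=\phi_1/(2\phi_2)$ tends to infinity as $\tau\to0$. If $\rho'$ had a first zero $\tau_1\le\tau_n$, the choice $q/g=\rho(\tau_1)$ would give $\tau_*=\tau_1$ and contradict \eqref{eq:simple}. So $\rho$ is strictly decreasing, and the phases are separated by $\rho(\tau_n)$.

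At $\tau=\tau_n$, \eqref{eq:dual} shows that $\psi$ is a multiple of the eigenvector $(\tau^pf_p)$ of Lemma~\ref{lem:spec} with $j=1$ and $\sigma=\lambda$. The constant term of \eqref{eq:eigen} is $1=\lambda(1+\sum_{k\ge1}h_k\tau^{2k}f_k)$, and $\lambda\,a\cdot\psi=1$. So the multiple is $1/(1-\lambda)$, and
\[
\sum_{p\ge1}\psi_p\,(\tau_n\sn^2v)^p=\frac{2}{n-2}\,(1-\cos\omega v).
\]
From $v^2=\sn^2v+\frac13(1+\tau_n^2)\sn^4v+\cdots$ we get $\psi_1=2g_n$ and $\psi_1/\psi_2=4\rho_n$. Both $\phi$ and $P\psi$ are top eigenvectors of $A$, so $\rho(\tau_n)=\psi_1/(4\psi_2)=\rho_n$. For $q/g\le\rho_n$ the condition $u_*=\frac12(\psi_1/g-q\psi_2/g^2)\ge1$ is the stated inequality.\qed

\section{Estimates on random trees}\label{sec:trees}
From now on \eqref{eq:hyp} holds, $u_*=1$, $\tau=\tau_*$ and $R=\tau/(4g)$. Vertices of trees are called \emph{nodes} and are listed in depth-first order. A node is one of its own ancestors. We write $|\sT|$ for the number of nodes of $\sT$.

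\subsection{Labelled trees}\label{sec:labelled}
Let
\[
\mu(0)=\frac1R,\qquad\mu(k)=\frac{\hat c_ka_k}{2R}\quad(k\ge1).
\]
This is a probability measure with full support, exponential tails and mean $1-4g\ff(\tau)$. It is critical in (G) and (D), and subcritical in (B). Under $\bP$ let $\sT$ be a Galton--Watson tree with offspring law $\mu$, labelled as follows. The root has label $\ell=0$. For a node $v$ with children $v_1,\ldots,v_k$, the increments of $\ell(v),\ell(v_1),\ldots,\ell(v_k)$ are uniform among the integer sequences with terms at least $-1$ and sum $0$. In depth-first order the labels then never drop by more than $1$.

We use the bijections of \cite{BDG,JS} in the form described in \cite[Section 2.1]{Mar22}. Join each node $v$ to its \emph{successor}, the next node in cyclic order with label $\ell(v)-1$, or to an extra vertex $x_\star$ if $\ell(v)$ is minimal. Then merge each internal node with its last child. The result is a $\hq$-Boltzmann map of perimeter $2$ pointed at $x_\star$. Its other vertices correspond to the leaves, its edges to the nodes, and its internal faces of degree $2k$ to the nodes with $k$ children. Up to a shift, the labels are the distances to $x_\star$. For perimeter $2p$ one uses $p$ independent trees whose root labels differ by at most $p$. Iterating the successor gives the \emph{leftmost geodesic} from a node. Following two of these until they merge shows that
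\begin{equation}\label{eq:Dcirc}
d(v,v')\le\ell(v)+\ell(v')-2\min_{[v,v']}\ell+2,
\end{equation}
where $[v,v']$ is the interval of nodes from $v$ to $v'$.

We will use the following theorem of Marzouk \cite{Mar18}, \cite[Theorem 2]{Mar22}, which builds on \cite{LG,Mie}.
\begin{itemize}
\item[(M)] Let $\mu$ be critical. Take uniform labelled trees with prescribed numbers of nodes of each outdegree, and $|\sT|\to\infty$. Suppose the empirical law of the outdegrees converges to $\mu$ together with its second moment, and the largest outdegree is $o(|\sT|^{1/2})$. Then, after scaling by $|\sT|^{-1/4}$, the label process converges uniformly in law to a multiple of the head of the Brownian snake. The map with its uniform vertex measure converges to a multiple of the Brownian sphere.
\end{itemize}
This applies in particular to $\bP(\,\cdot\mid|\sT|=k)$ as $k\to\infty$. The Brownian sphere is homeomorphic to the $2$-sphere \cite{LGP}.

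By the many-to-one formula, the expected sum over the nodes of a given generation of a function of the ancestral labels is an expectation for a random walk. For critical $\mu$ this walk is centred, has exponential tails, and takes the steps $\pm1$ with positive probability.

\begin{lemma}\label{lem:labels}
In phases (G) and (D), for all integers $r,T,t\ge1$:
\begin{enumerate}[(i)]
\item $cr^{-2}\le\bP(\min\ell\le-r)\le Cr^{-2}$;
\item with probability at least $1-Ct^{-3}$, every node with label at most $-T-t$ has an ancestor with label exactly $-T$.
\end{enumerate}
In all three phases $\bE[\Lambda^{9/2}/V]<\infty$, where $\Lambda=\max|\ell|$ and $V$ is the number of leaves.
\end{lemma}
\begin{proof}
The lower bound in (i) follows from (M) and $\bP(|\sT|\ge r^4)\ge cr^{-2}$. For the upper bound write $P(r)=\bP(\min\ell\le-r)$. The height exceeds $\eps r^2$ with probability at most $C/(\eps r^2)$. Consider the nodes below that height which are the first on their ancestral line with label at most $-r/2$. By Kolmogorov's inequality their expected number is at most $C\eps$. The expected number of them with label below $-2r/3$ is at most $Cr^2e^{-cr}$. So $P(r)\le C/(\eps r^2)+C\eps P(r/3)+Cr^2e^{-cr}$. For small $\eps$ this implies that $r^2P(r)$ is bounded.

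For (ii), the overshoot of the walk below any level has exponential tails, uniformly in the level. The potential kernel of the walk is harmonic away from $0$ and grows linearly \cite[\S\S28--29]{Spi}. By optional stopping, the walk started at $-T-j$ passes below $-T-t/2$ before hitting $-T$ with probability at most $Cj/t$. So the nodes that first pass below $-T-t/2$ with no ancestor at $-T$ have expected number at most $C/t$. Those among them below $-T-3t/4$ have expected number at most $Ce^{-ct}$. By (i) each of the others has a descendant at or below $-T-t$ with probability at most $Ct^{-2}$.

For the last claim note that $\Lambda\le|\sT|$, which settles the subcritical case. In the critical case $\bP(|\sT|=k)\le Ck^{-3/2}$. Given $|\sT|=k$, the following hold outside an event of superpolynomially small probability. The height is at most $k^{0.55}$, by the sub-Gaussian bound of \cite{ADJ}. Then $\Lambda\le k^{0.3}$, by the many-to-one formula. Also $V\ge\mu(0)k/2$. It remains to note that $\sum_kk^{-3/2}k^{1.35}k^{-1}<\infty$.
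\end{proof}

\subsection{Decorated trees and blocks}\label{sec:blocks}
We encode loop-decorated maps of perimeter $2$ by marked Galton--Watson trees in two ways.

In phase (G) we \emph{decorate} the labelled tree. Independently, the face of a node with $k$ children receives a ring with filling $\mathfrak u$ with probability $ng^{2k}\wt(\mathfrak u)/\hat q_k$, and stays empty otherwise. Thus the mark of a node consists of $k$ children and the filling $\mathfrak u$ with probability
\begin{equation}\label{eq:fill}
R^{-1}\lambda\,a_k\,g^k\wt(\mathfrak u).
\end{equation}
We still write $\bP$ for this law. It produces a loop-decorated map with a marked gasket vertex, sampled proportionally to its weight.

In phases (B) and (D) we cut along loops of length $2$. The \emph{block} of a loop-decorated map of perimeter $2$ is obtained by replacing the filling of each outermost loop of length $2$ by a hole. Under the Boltzmann law $\prob$ these fillings are independent copies of the whole map. We obtain a finite Galton--Watson tree whose marks are independent blocks, with one child per hole.

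\begin{lemma}\label{lem:diam}
The filling of a node in phase (G), and the block in phases (B) and (D), have a finite expected number of vertices and of uncrossed edges. Their diameter has a finite moment of order $9/2$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the identity in (G), and the projection that removes the index $1$ in (B) and (D). In all cases $\lambda A\Pi$ has spectral radius less than $1$. Let $Z$ be a non-negative function of a component, and let $z_k$ be $g^k$ times the $\hq$-weighted sum of $Z$ over maps of perimeter $2k$. Argue as for \eqref{eq:Phi}. The expected sum of $Z$ over the components surrounded by $j$ loops is $R^{-1}\lambda\,a\cdot(\lambda A)^jz$ for a filling, and $((\lambda A\Pi)^jz)_1/w_1$ for a block. This decays exponentially in $j$ whenever $z_k\le Ck^6a_k$.

For the number of vertices $z=a$. Marking an edge is equivalent to marking an unweighted face of degree $2$, so for the number of edges $z_k=A_{k1}/(2g)$. The expected number of holes of a block is at most $1$, because the tree of blocks is finite. For $Z=(1+\diam)^{9/2}$ we pass to pointed maps and divide by the number of vertices. Lemma~\ref{lem:labels} then gives $z_k\le Ck^{11/2}a_k\,\bE[(1+\Lambda)^{9/2}/V]$.

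Each component is joined by an edge to the component surrounding it. So the diameter is at most $2+2\sum_j\Delta_j$, where $\Delta_j$ is the largest value of $1+\diam$ among the components surrounded by $j$ loops. Minkowski's inequality finishes the proof.
\end{proof}

\subsection{Conditioning on the total mass}
The next lemma adapts the absolute continuity argument used for conditioned trees in \cite{Kor}.

\begin{lemma}\label{lem:mass}
Let $\sT$ be an almost surely finite Galton--Watson tree with i.i.d.\ marks. A mark determines the number $\xi$ of children and an integer mass $\eta\ge0$. Suppose that $\xi$ takes the values $0$ and $1$ with positive probability, that $0<\bar\eta=\expec\eta<\infty$, and that the total mass $M$ satisfies $\prob(M=N)\sim CN^{-1-1/\alpha}$ with $\alpha\in\{3/2,2\}$. Then $\expec\xi=1$ and $\expec\xi^\beta<\infty$ for $\beta<\alpha$. Conditionally on $M=N$, as $N\to\infty$:
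\begin{enumerate}[(a)]
\item $|\sT|/N\to1/\bar\eta$ in probability;
\item for any integrable function $\zeta$ of the mark, $\max_{k\le|\sT|}|\zeta_1+\cdots+\zeta_k-k\expec\zeta|=o(N)$ in probability, and in particular $\max_k|\zeta_k|=o(N)$;
\item the height process, scaled by $N^{1/\alpha-1}$, converges uniformly in law to a multiple of the excursion coding the $\alpha$-stable tree.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M^{(j)}$ and $K^{(j)}$ be the mass and the size of a forest of $j$ independent trees. Then $M^{(j)}/j^\alpha$ converges to a positive $1/\alpha$-stable variable, with density $f$ say. By the law of large numbers $M^{(j)}/K^{(j)}\to\bar\eta$. Hence $|\sT|$ is also in a normal domain of attraction, and $\prob(|\sT|>x)\sim\prob(M>\bar\eta x)$. The equation $\expec z^{|\sT|}=z\,\expec[(\expec z^{|\sT|})^\xi]$ then gives $\expec s^\xi-s\sim C(1-s)^\alpha$ as $s\uparrow1$. So $\xi$ has mean $1$ and lies in the normal domain of attraction of an $\alpha$-stable law.

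Put $k_N=\lfloor N/\bar\eta\rfloor$. By the cycle lemma and Gnedenko's local limit theorem \cite[Chapter 4]{IL}, $\prob(|\sT|=k)\sim Ck^{-1-1/\alpha}$. Comparing tails gives $\prob(|\sT|=k_N)\sim\bar\eta\,\prob(M=N)$.

Conditionally on $|\sT|=k_N$, statement (c) is the theorem of Aldous and Duquesne \cite{Ald,Duq}. Statement (b) also holds under this conditioning. Indeed the marks are a cyclic shift of an i.i.d.\ sequence conditioned on $\sum(\xi_i-1)=-1$, and each half of that sequence has bounded density with respect to the unconditioned law.

Fix $\theta<1$ and look at the marks of the first $k=\lfloor\theta k_N\rfloor$ nodes. Let $y$ be their mass and $j$ the number of subtrees still to be explored. The ratio of their laws under the two conditionings is
\[
\frac{\prob(M^{(j)}=N-y)}{\prob(K^{(j)}=k_N-k)}\cdot\frac{\prob(|\sT|=k_N)}{\prob(M=N)} .
\]
Given $|\sT|=k_N$ we have $y/N\to\theta$, and $j/N^{1/\alpha}$ is tight in $(0,\infty)$ by the convergence of the \L ukasiewicz path \cite{Duq}. The local limit theorem, with the densities $f$ and $\bar\eta f(\bar\eta\,\cdot)$, shows that the ratio tends to $1$ in probability. So the two laws of the first $k$ marks are asymptotically equal in total variation.

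In particular $|\sT|\ge\theta k_N$ with high probability given $M=N$. The event $\{M=N,\ |\sT|>(1+\eps)k_N\}$ is exponentially unlikely because $\eta\ge0$. This proves (a). The law of the marked tree is invariant under reversing the order of all children. In the reversed order, the nodes of index greater than $k$ are among the first $|\sT|-k+H+1$, where $H=o(N)$ is the height of node $k+1$. Applying the same comparison in the reversed order bounds their contribution to (b) and (c), and this bound vanishes as $\theta\to1$.
\end{proof}

In both encodings of Section~\ref{sec:blocks}, let $\varpi\eta$ be the sum of $\deg(f)/2-1$ over the faces of $\mm$ belonging to the mark. The map then has $2+\varpi M$ vertices. By Lemma~\ref{lem:diam}, Theorem~\ref{thm:phase} and \eqref{eq:ratio}, Lemma~\ref{lem:mass} applies with $\alpha=2$ in (G) and (B), and with $\alpha=3/2$ in (D). We write $\bP_N$ and $\prob_N$ for $\bP$ and $\prob$ conditioned on $N$ vertices. With $\zeta=\diam^{9/2}$ we find that, with high probability,
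\begin{equation}\label{eq:maxdiam}
\text{all fillings under $\bP_N$, and all blocks under $\prob_N$, have diameter at most $N^{2/9}$}.
\end{equation}

\section{The branched and dual phases}\label{sec:branched}
We prove Theorem~\ref{thm:limit} in phases (B) and (D) for $p=1$. The strategy is the one used for block-weighted maps in \cite{Stu20,FS}.

For a node $v$ of the tree of blocks let $\partial v$ be the pair of boundary vertices of its block. These two vertices are adjacent, and they separate the descendants of $v$ from the rest of the map. So for an ancestral line $v_0,v_1,\ldots$ the distance $Y_{i,k}=d_\mm(\partial v_i,\partial v_k)$ depends only on the blocks of $v_i,\ldots,v_{k-1}$ and the holes through which the line passes. Moreover
\begin{equation}\label{eq:almost}
0\le Y_{i,k}-Y_{i,j}-Y_{j,k}\le1,\qquad i\le j\le k .
\end{equation}
In the many-to-one formula these blocks become i.i.d., biased by $\xi$ and with a uniform marked hole. Write $\hat\expec$ for this law. By H\"older's inequality and Lemmas~\ref{lem:diam} and \ref{lem:mass},
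\[
1\le\hat\expec\,Y_{0,1}\le\expec[\xi\diam]\le\|\xi\|_{9/7}\,\|\diam\|_{9/2}<\infty .
\]
By \eqref{eq:almost} there is a $\kappa\in[1,\infty)$ with $|\hat\expec\,Y_{0,l}-\kappa l|\le1$ for all $l$.

Let $H_N=N^{1-1/\alpha}\ge N^{1/3}$. Fix $Q,\eps>0$ and an integer $l>Q/\eps$. On the event \eqref{eq:maxdiam} and for $h\le QH_N$, the distance $Y_{0,h}$ is within $h/l+O(N^{2/9})$ of the sum of the variables $\min(Y_{il,(i+1)l},\,2lN^{2/9})$, $i<\lfloor h/l\rfloor$. Under $\hat\expec$ these are i.i.d., with mean within $1+o(1)$ of $\kappa l$ and variance $O(N^{2/9})$. By Bernstein's inequality their sum deviates from its mean by more than $\eps H_N$ with probability at most $2\exp(-cN^{1/9})$. This bound survives the sum over $h\le QH_N$ and the division by the polynomially small probability of having $N$ vertices. Since the height is of order $H_N$, we conclude that under $\prob_N$
\[
\max_v\big|d_\mm(\partial v_0,\partial v)-\kappa\,\mathrm{height}(v)\big|=o(H_N)\quad\text{in probability},
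\]
where $v_0$ is the root.

A path between two blocks passes through the block of their last common ancestor. So, by \eqref{eq:almost} and \eqref{eq:maxdiam}, $d_\mm$ differs uniformly by $o(H_N)$ from $\kappa$ times the tree distance between the blocks. By Lemma~\ref{lem:mass}(b) the number of vertices in the first $k$ blocks is uniformly close to a linear function of $k$. Together with Lemma~\ref{lem:mass}(c) this gives the Gromov--Hausdorff--Prokhorov convergence to a multiple of the $\alpha$-stable tree, which for $\alpha=2$ is the Brownian tree.\qed

\section{Distances across the loops}\label{sec:fpp}
In this section we are in phase (G). Let $d_\gs\ge d_\mm$ be the graph distance of the gasket, and $x$ the vertex of the root node.

\begin{proposition}\label{prop:fpp}
There is a $\chi\in(0,1]$ such that under $\bP_N$
\[
N^{-1/4}\max_{y,z\in\gs}\big|d_\mm(y,z)-\chi\,d_\gs(y,z)\big|\to0\quad\text{in probability}.
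\]
\end{proposition}

Following Curien and Le Gall \cite{CLG}, we obtain $\chi$ from the subadditivity of a point-to-line distance. We replace their skeleton decomposition by the slices of \cite{BG,LG} attached to the subtrees whose ancestral labels hit a given level \emph{exactly}. Lemma~\ref{lem:labels}(ii) shows that the rest of the tree stays almost entirely above that level.

\subsection{Links, slices and strips}\label{sec:strips}
Each node \emph{owns} some \emph{links}. It owns the edge to its successor, of length $1$. If its face has a filling, it also owns a link between any two corners of the face, whose length is that of a shortest path between them through the filling. On $\gs$, the distance $d_\mm$ is the path metric of the links. Paths below are paths of links. A link owned by a node with $k\ge1$ children changes the label by at most $k$, and its ends have labels within $k$ of that of the node.

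The face of a node $v$ with children $v_1,\ldots,v_k$ is bounded by initial segments of the leftmost geodesics from $v$, from the $v_i$, and from the last leaves of the subtrees of $v_1,\ldots,v_{k-1}$. So all links are determined by the marks and the successor rule.

Let $\sS$ be the subtree of descendants of a node with label $r$. Its \emph{left boundary} consists of the vertices of the first nodes of $\sS$ with labels $r,r-1,\ldots$. The other vertices of $\sS$ are \emph{interior}. Its \emph{right boundary} consists of its root vertex and the vertices of the first nodes after $\sS$ with labels $r-1,r-2,\ldots$. Both boundaries are geodesics from the root of $\sS$. The successor rule gives the \emph{slice property}: the links owned by $\sS$ end in $\sS$ or on its right boundary, in a way determined by $\sS$, and no other link ends at an interior vertex of $\sS$. We will use the following consequence.
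\begin{itemize}
\item[(L)] Remove disjoint subtrees whose roots have labels at most $r$. One can still read off, apart from the final vertex, every path that starts outside them and is stopped on first reaching a label at most $r$, together with its length.
\end{itemize}
Indeed, such a path could use a link owned by a removed subtree only after touching its boundary. Also, a search for the next node with a given label above $r$ ends before it enters a removed subtree.

Given decorated trees $\sT_a,\ldots,\sT_b$ with root label $0$ and an integer $t$, we build the \emph{strip} $G_t(\sT_a,\ldots,\sT_b)$. Insert single nodes with labels $-1,\ldots,-t+1$ between consecutive trees, and a final ray of single nodes with labels $-1,-2,\ldots$ after $\sT_b$. Then apply the successor rule in linear order. The bound \eqref{eq:Dcirc} holds in strips too.
\begin{itemize}
\item[(C)] Suppose $\sT_a,\ldots,\sT_b$ are disjoint subtrees, listed in order, of the tree (in cyclic order) or of a strip. Suppose their roots have the same label $r$, and all nodes between consecutive ones have labels above $r-t$. Send each inserted node of label $j$ to the first node with label $r+j$ after the preceding tree. This commutes with the successor rule, so it sends paths of $G_t(\sT_a,\ldots,\sT_b)$ to paths of the same length.
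\end{itemize}
In the cyclic case we apply (C) only to labels that occur in the tree.

For an integer $T$ set
\[
t=t(T)=\lceil T^{0.95}\rceil,\qquad m=m(T)=\lceil T^{2.05}\rceil .
\]
Let $G_T^*=G_t(\sT_{-m},\ldots,\sT_m)$ with independent trees of law $\bP$. Let $X_T$ be the distance in $G_T^*$ from the root of $\sT_0$ to the set $\{\ell\le-T\}$, and put $\chi(T)=\bE X_T/T$. The leftmost geodesic shows that $X_T\le T$. In the map coded by a single tree, let $\mathsf d(r)$ be the distance $d_\mm$ from $x$ to $\{\ell\le-r\}$.

\subsection{The time constant}
Fix levels $r_j=r_0-jT$ with $r_0<0$, and start from $Z$ independent trees. Let $\cF_0$ be the ordered family of subtrees rooted at the nodes that are the first on their ancestral line with label exactly $r_0$. Define $\cF_{j+1}$ in the same way inside the trees of $\cF_j$, with the label $r_{j+1}$. Let $\cG_j$ be generated by everything except the contents of the trees of $\cF_j$. This is a filtration. Given $\cG_j$, the trees of $\cF_j$ are independent with law $\bP$, up to a shift of the labels. By the many-to-one formula $\bE|\cF_j|\le Z$.

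We call $\cF_0,\ldots,\cF_J$ \emph{clean} if no node has more than $t$ children and, for each $j\le J$, all nodes outside $\cF_j$ have labels above $r_j-t$. In a strip we disregard the final ray here. A tree has more than $t^{20}$ nodes with probability $O(t^{-10})$, and $\mu$ has exponential tails. So Lemma~\ref{lem:labels}(ii) gives
\begin{equation}\label{eq:clean}
\bP(\text{not clean})\le CZ(J+1)\,t^{-3}.
\end{equation}

\begin{lemma}\label{lem:descent}
As $L\to\infty$, uniformly in $T\in[L^{0.9},L^{0.92}]$:
\begin{enumerate}[(i)]
\item $\bP\big(X_L>\chi(T)L+CL^{0.99}\big)\le CL^{-0.03}$;
\item $\bP\big(\min\ell\le-\rho L,\ \mathsf d(\rho L)>\chi(T)\rho L+3\eps L\big)=o(L^{-2})$ for fixed $\rho>2\eps>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we work in $G_L^*$, with $r_0=-t(L)$ and $J=\lceil L/T\rceil$. For (ii) we work in the map, with $r_0=-\lceil\eps L\rceil$ and $J$ maximal such that $r_J\ge-(\rho-\eps)L$. By \eqref{eq:clean} the families are clean outside an event of probability $O(L^{-0.4})$ in (i) and $O(L^{-2.4})$ in (ii).

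We construct $\cG_j$-measurable nodes $y_j$, starting from the root $y_0$ of $\sT_0$ or of $\sT$. Given $y_j$, take the first tree of $\cF_j$ after it. The \emph{window} consists of this tree and the $m$ trees of $\cF_j$ on either side. If there are not enough trees, the construction stops. Otherwise form the strip of the window, which given $\cG_j$ has the law of $G_T^*$. Choose a shortest path from its central root to level $r_{j+1}$, and call its length $Y_j$. Let $y_{j+1}$ be the last vertex of this path above level $r_{j+1}$, represented by its leaf or, for an inserted node, by its image as in (C). We also stop if that image does not exist, which cannot happen on the event in (ii).

By (L) the path can be chosen so that $Y_j$ and $y_{j+1}$ are $\cG_{j+1}$-measurable. Put $Y_j=0$ after stopping. Then $0\le Y_j\le T$ and $\bE[Y_j\mid\cG_j]\le\chi(T)T$. By Azuma's inequality
\[
\bP\Big(\sum_{j<J}Y_j>\chi(T)JT+L^{0.99}\Big)\le\exp(-cL^{0.06}).
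\]

Suppose the families are clean and the construction does not stop. By (C), $y_{j+1}$ is within distance $Y_j$ of the central root of window $j$. Its label is at most $r_{j+1}+t$, so by \eqref{eq:Dcirc} it is within $3t+2$ of the next central root. Likewise $y_0$ is within $|r_0|+2t+2$ of the first central root. Hence
\[
d(y_0,y_J)\le|r_0|+\sum_{j<J}Y_j+CJt,\qquad Jt\le CL^{0.96}.
\]
In (i) we have $\ell(y_J)\le-L$. In (ii) a further $\eps L+T+t$ steps of the leftmost geodesic reach level $-\rho L$. This gives the two bounds. It remains to show that stopping is unlikely. Note that $JmL^{-2}\le CL^{-0.03}$.

In (ii), on the clean event, stopping requires that some $\cF_j$ has at most $2m$ trees, one of which reaches level $-\rho L$. By Lemma~\ref{lem:labels}(i), applied to the event $\cF_j\ne\emptyset$ and to each tree, this has probability at most $CJ(\eps L)^{-2}m(\eps L)^{-2}=o(L^{-2})$.

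In (i), call a tree a \emph{marker} if it reaches level $-3L$. By the lower bound in Lemma~\ref{lem:labels}(i), there is a marker on each side of $\sT_0$ except with probability $\exp(-cL^{0.05})$. By the upper bound, no window, complete or not, contains a marker except with probability $CJmL^{-2}$. On the clean event each marker contains a marker of the next family. Suppose that $\cF_j$ has a marker on each side of $y_j$, as is the case for $j=0$. Then the window lies strictly between two markers, so it is complete. The node $y_{j+1}$ comes after the left marker, and before every node to the right of the window with label at most $r_{j+1}$. So $\cF_{j+1}$ has a marker on each side of $y_{j+1}$, and the construction never stops.
\end{proof}

Part (i) gives $\chi(L)\le\chi(T)+CL^{-0.01}$ for $T\in[L^{0.9},L^{0.92}]$. Given a large $T_0$, every sufficiently large $L$ is the end of a chain of integers $T_0,T_1,\ldots,T_k=L$ with $T_i\in[T_{i+1}^{0.9},T_{i+1}^{0.92}]$. Summing the errors gives $\limsup_L\chi(L)\le\chi(T_0)+CT_0^{-0.01}$. So $\chi(T)$ converges to some $\chi\in[0,1]$. The bounded variable $X_T/T$ has mean tending to $\chi$, and by (i) it exceeds $\chi+\eps$ with vanishing probability. Therefore
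\begin{equation}\label{eq:lln}
X_T/T\to\chi\quad\text{in probability}.
\end{equation}

\subsection{The lower bound}
We first show that shortcuts save at most a constant factor.

\begin{lemma}\label{lem:peierls}
There is a $C_0$ such that, with $\bP$-probability $1-O(L^{-10})$, all $y,z\in\gs$ satisfy $d_\gs(y,z)\le C_0\,d_\mm(y,z)+\log^2L$.
\end{lemma}
\begin{proof}
Glue the two sides of the root face, so that all faces are weighted. For $y\ne z$ take a shortest chain of faces $f_1,\ldots,f_j$ of $\gs$, with $y\in f_1$, $z\in f_j$ and consecutive faces sharing a vertex. The faces are distinct, and so are the shared vertices. If $f_i$ has degree $2k_i$, then $j\le d_\mm(y,z)$ and $d_\gs(y,z)\le\sum k_i$.

Splitting the shared vertices merges the chain into one face and yields a map of perimeter $2\sum k_i$. The operation can be reversed given the $k_i$ and the position of one corner in each face. Since $W^{(p)}(\hq)\le(4R)^p$, the maps with a marked chain of given degrees have total weight at most $\prod_i2k_i\hat c_{k_i}\tau^{k_i}$. For small $\theta>0$ the sum $S=\sum_k2k\hat c_k\tau^ke^{\theta k}$ is finite. So for $C_0$ large, the maps with a chain such that $\sum k_i>C_0j+\log^2L$ have total weight at most
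\[
\sum_{j\ge1}S^je^{-\theta(C_0j+\log^2L)}\le e^{-\theta\log^2L}.
\]
With probability $1-O(L^{-10})$ the gasket has at most $L^{20}$ edges. It can then be rooted and pointed in $O(L^{40})$ ways, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:level}
For fixed $\rho,\beta,\eps'>0$,
\[
\bP\big(|\sT|\ge\beta L^4,\ \min\ell\le-\rho L,\ |\mathsf d(\rho L)-\chi\rho L|>\eps'L\big)=o(L^{-2}).
\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem:descent}(ii) bounds the upward deviations. For the downward ones fix a small $\eps<1/3$ and then $\delta<\eps$. Let $T=\lfloor\delta L\rfloor$ and $r_0=-\lceil\eps L\rceil$, and let $J\le\rho/\delta$ be maximal such that $r_J\ge-(\rho-\eps)L$. By \eqref{eq:clean} and Lemma~\ref{lem:peierls} we may assume that the families are clean and that the bound of Lemma~\ref{lem:peierls} holds.

In each $\cF_j$ mark every $\lceil\zeta T^2\rceil$-th tree. The roots of the marked trees are the \emph{grid roots}, and they cut $\cF_j$ into \emph{cells}. We discard the following events, where $j<J$.
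\begin{enumerate}[(1)]
\item Some vertex at $d_\gs$-distance at least $\eps L/2$ from $x$ and $x_\star$ has a $d_\gs$-ball of radius $(C_0+7)\delta L$ that meets every path of edges of $\gs$ from $x$ to $x_\star$.
\item $|\cF_j|>QT^2$.
\item A cell of $\cF_j$ contains two trees that reach level $r_j-\eps T$.
\item In the strip formed by all trees of $\cF_j$, listed cyclically from some marked tree, some grid root is within distance $(\chi-\eps)T$ of level $r_{j+1}$.
\end{enumerate}
Given $|\sT|\ge\beta L^4$, the ratio $|\sT|/L^4$ is tight. So by (M) the rescaled gasket converges to a randomly scaled Brownian sphere. In a geodesic space homeomorphic to the sphere, compactness gives for each $\eps$ a radius such that no ball of that radius separates two points at distance at least $\eps/4$ from its centre. Up to a change of constants this property passes to geodesic spaces that are close in the Gromov--Hausdorff sense. Hence (1) contributes at most $o_\delta(1)L^{-2}$, where $o_\delta(1)\to0$ as $\delta\to0$.

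Event (2) has probability at most $1/(QT^2)$, and $\bP(\cF_j\ne\emptyset)\le C(\eps L)^{-2}$. Given $\cG_j$ with $|\cF_j|\le QT^2$, event (3) has probability at most $C(Q/\zeta+1)\zeta^2\eps^{-4}$. Also $QT^2\le m$ for large $L$, so by (C) each distance in (4) stochastically dominates $X_T$. By \eqref{eq:lln}, event (4) has conditional probability $o(1)$. Choosing $\delta$, then $Q$, then $\zeta$, we make the total discarded probability an arbitrarily small multiple of $L^{-2}$.

Outside (3), \eqref{eq:Dcirc} shows that each root of $\cF_j$ is within $2\eps T+2$ of one of the two grid roots bounding its cell. Now take a shortest path from $x$ to level $-\rho L$, and let $\sigma_j$ be the first time its label is at most $r_j$. We claim that for each $j<J$ its part between $\sigma_j$ and $\sigma_{j+1}$ has length at least $(\chi-3\eps)T-2t-2$.

Call a vertex \emph{high} if its label exceeds $r_j-2t$ and it is not interior to a tree of $\cF_j$. By cleanness and the slice property, the vertex at time $\sigma_j$ is high, and so are both ends of every link not owned by $\cF_j$. Let $z$ be the last high vertex before time $\sigma_{j+1}$, and let $\pi$ be the part of the path from $z$ to time $\sigma_{j+1}$. All links of $\pi$ are owned by $\cF_j$. The vertex $z$ lies on the boundary of the tree $\sS$ that owns the first one, within $2t$ of its root. We may assume that $\pi$ has length less than $T$. By Lemma~\ref{lem:peierls} it then stays within $d_\gs$-distance $(C_0+1)T$ of $z$.

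The same reasoning shows that every path from $x$ to $x_\star$ passes within $2t$ of a root of $\cF_j$. The label of $z$ puts it at distance at least $\eps L/2$ from $x$ and $x_\star$. Since (1) fails, some root of $\cF_j$ is at $d_\gs$-distance more than $(C_0+6)T$ from $z$. So some grid root $z'$ is at distance more than $(C_0+5)T$ from $z$. The labels on $\pi$ exceed $r_j-2T$, so $\pi$ avoids the leftmost geodesic from $z'$.

Consider the strip of $\cF_j$ listed from $z'$. Each link of $\pi$ has a copy in this strip, owned by the same node. After $z$, the path $\pi$ visits only interior vertices and vertices with label at most $r_j-2t$. Neither kind has a copy among the nodes inserted between trees. Nor has it a copy on the final ray, whose part at these labels corresponds to the leftmost geodesic from $z'$. So the copies of the links form a path in the strip.

The root of $\sS$ is within $2\eps T+2$ of a grid root in this strip. Indeed, the only other possibility is that it is this close in the map to $z'$, at the far end of the last cell, and that is excluded by the choice of $z'$. Since (4) fails, the claim follows.

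Summing over $j<J$ and using $JT\ge(\rho-3\eps)L-1$ gives $\mathsf d(\rho L)\ge\chi\rho L-C(1+\rho)\eps L$ for large $L$. It remains to take $\eps$ small compared with $\eps'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fpp}}
Let $L=\lfloor N^{1/4}\rfloor$. Under $\bP_N$, given the numbers of nodes of each outdegree, the labelled tree is uniform. Lemma~\ref{lem:mass}(b), with $\zeta=\one_{\{\xi=k\}}$ and $\zeta=\xi^2$, verifies the assumptions of (M). In particular the rescaled label process is tight.

We need a local bound for the mass $M^{(j)}$ of $j$ independent trees. The local limit theorem gives $\sup_y\bP(M^{(j)}=y)\le Cj^{-2}$. By symmetry,
\[
y\,\bP(M^{(j)}=y)=j\sum_{i\ge1}i\,\bP(M=i)\,\bP(M^{(j-1)}=y-i)\le Cj\Big(j^{-2}\sum_{i\le j^2}i^{-1/2}+j^{-1}\Big)\le C .
\]

Fix $\rho,\beta,\eps>0$. Remove the subtrees rooted at the nodes that are the first on their ancestral line with label at most $-\rho L$, and let $M'$ be their total mass. Let $E$ be the event that at least one subtree is removed, at least $\beta L^4$ nodes remain, and $|\mathsf d(\rho L)-\chi\rho L|>\eps L$. By (L) this event does not depend on the contents of the removed subtrees, and $\bP(E)=o(N^{-1/2})$ by Lemma~\ref{lem:level}. The local bound gives
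\[
\bP(E,\ M'\ge\beta N,\ \mm\text{ has $N$ vertices})\le\frac{C}{\beta N}\,\bP(E)=o(N^{-3/2}).
\]
By \eqref{eq:ratio} it follows that $\bP_N(E,\,M'\ge\beta N)\to0$.

Suppose $\min\ell\le-(\rho+\eps)L$. By tightness of the labels, an initial interval of nodes remains and an interval around the minimum is removed, both of length proportional to $N$. By Lemma~\ref{lem:mass}(b), the conditions involving $\beta$ then hold with $\bP_N$-probability close to $1$ when $\beta$ is small. Hence
\[
\bP_N\big(\min\ell\le-(\rho+\eps)L,\ |\mathsf d(\rho L)-\chi\rho L|>\eps L\big)\to0 .
\]
For $\rho L\le-\min\ell$ we have $0\le d_\mm(x,x_\star)-\mathsf d(\rho L)\le d_\gs(x,x_\star)-\rho L$. Taking $\rho$ in a fine finite grid, we obtain
\begin{equation}\label{eq:twopoint}
d_\mm(x,x_\star)-\chi\,d_\gs(x,x_\star)=o(L)\quad\text{in $\bP_N$-probability}.
\end{equation}
Lemma~\ref{lem:peierls} also holds with high probability under $\bP_N$, so $\chi\ge1/C_0>0$.

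Glue the two sides of the root face. Given the unrooted map and its gasket, the root edge is a uniform oriented edge of $\gs$, and $x_\star$ is an independent uniform vertex of $\gs$. So \eqref{eq:twopoint} holds for all but a vanishing fraction of the pairs formed by an edge and a vertex of $\gs$. By \eqref{eq:Dcirc}, tightness of the labels and Lemma~\ref{lem:mass}(b), the smallest fraction of edges or of vertices in a $d_\gs$-ball of radius $\eps L$ is bounded away from $0$ in probability. So any two vertices are within $\eps L$ of such a pair. Since $d_\mm\le d_\gs$, the estimate extends to all pairs.\qed

\section{Proof of Theorem \ref{thm:limit}}\label{sec:end}

\subsection{The generic phase}
Let $p=1$. Under $\bP_N$, (M) and Proposition~\ref{prop:fpp} show that $(\gs,N^{-1/4}d_\mm)$ converges to a multiple of the Brownian sphere. Assign each vertex of a filling to its node. By \eqref{eq:maxdiam} and the exponential tails of $\mu$, it lies within $o(N^{1/4})$ of the vertex of that node. By Lemma~\ref{lem:mass}(b), both the leaves and the vertices of the fillings are spread uniformly along the depth-first order. With \eqref{eq:Dcirc} and tightness of the labels, this shows that the uniform measures on $\gs$ and on $\mm$ are at Prokhorov distance $o(N^{1/4})$. So $(\mm,N^{-1/4}d_\mm)$ has the same limit under $\bP_N$.

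It remains to remove the bias caused by the marked gasket vertex. Glue the two sides of the root face, and let $\prob_N$ be the law of $\mm_N$. For a component $\mathfrak c$ write $e(\mathfrak c)$ and $v(\mathfrak c)$ for its numbers of edges and vertices, and let $e=\sum_{\mathfrak c}e(\mathfrak c)$. Under $\prob_N$ the root may be any uncrossed edge. Under $\bP_N$ the root and the marked vertex lie in the same component. So on unrooted maps
\begin{equation}\label{eq:RN}
\frac{\rmd\bP_N}{\rmd\prob_N}=\frac{gF_N^{(1)}}{[u^{N-1}]\,a_1(\tau(u))}\cdot\frac{\sum_{\mathfrak c}e(\mathfrak c)v(\mathfrak c)}{e}.
\end{equation}
By \eqref{eq:ratio} and \eqref{eq:Phiid} the first factor is asymptotic to $\psi_1/(ND^2a_1)$.

We evaluate the second factor under $\bP_N$ using Lemma~\ref{lem:mass}(b) and \eqref{eq:fill}. Per vertex of $\gs$, there are asymptotically $R=a_1/(2g)$ edges of $\gs$ and $1+\lambda\,a\cdot\Phi=1/D$ vertices of $\mm$. Let $\mathbf e_1$ be the first basis vector. As in the proof of Lemma~\ref{lem:diam}, the number of uncrossed edges of $\mm$ per vertex of $\gs$ tends to
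\[
\frac{1}{2g}\Big(a_1+\lambda\,a\cdot(I-\lambda A)^{-1}A\mathbf e_1\Big)=\frac1{2g}\big((I-\lambda B)^{-1}a\big)_1=\frac{\psi_1}{2gD}.
\]
Thus $v(\gs)\sim DN$ and $e(\gs)/e\to Da_1/\psi_1$, while every other component has $o(N)$ vertices. The second factor in \eqref{eq:RN} is therefore asymptotic to $ND^2a_1/\psi_1$.

So the density \eqref{eq:RN} tends to $1$ in $\bP_N$-probability. This implies that the laws of the unrooted map under $\bP_N$ and $\prob_N$ are asymptotically equal in total variation. Both the scaling limit and the size $DN$ of the largest component carry over to $\prob_N$.

\subsection{Other perimeters}
Let $p\ge2$, in any of the three phases. Insert in the root face of $\mm_N$ a ring of length $2p$ whose filling is a path with $p$ edges, and call such a configuration a \emph{pattern}. This adds $p+1$ vertices and changes distances by at most $p$. The resulting unrooted map has a density with respect to $\prob_{N+p+1}$ proportional to the number of patterns divided by $e$, and this ratio is at most $1$.

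Up to a bounded error, the numerator and the denominator are sums over the nodes of integrable functions of the marks, with positive means (Lemma~\ref{lem:diam}). By Lemma~\ref{lem:mass}(b) the ratio converges in probability to a positive constant. In phase (G) we use here the comparison of $\prob_N$ with $\bP_N$. The density therefore tends to $1$ in $L^1$, and the conclusions for $p=1$ carry over. This completes the proof of Theorem~\ref{thm:limit}.\qed

\end{document}
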